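# Gibbons' conjecture for the $p$-Laplacian with continuous nonlinearities: rigidity and counterexamples

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study entire solutions of $-\Delta_pu=f(u)$ with $|u|\le1$ that tend uniformly to $\pm1$ as $x_N\to\pm\infty$. Here $1<p<\infty$ and $f$ is merely continuous. We prove that such solutions are always one-dimensional if $N\le3$, and are one-dimensional in every dimension under an integral condition on the potential. In particular, Gibbons' conjecture holds for every $p\in(1,2]$ and every Lipschitz $f$. When $N\ge4$ and $f$ has finitely many zeros, the integral condition is sharp. For $-\Delta_pu=u-u^3$, one-dimensional symmetry holds if and only if $p\le2$ or $N\le3$.

## 1. Introduction

Throughout, $N\ge2$, $n=N-1$, $x=(x',y)\in\mathbb R^n\times\mathbb R$, $1<p<\infty$, $p'=p/(p-1)$ and $f\in C([-1,1])$. We consider weak solutions $u\in C^1(\mathbb R^N)$ of
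$$
-\Delta_pu=f(u),\qquad |u|\le 1,\qquad \lim_{y\to\pm\infty}u(x',y)=\pm1\ \text{ uniformly in }x'. \tag{P}
$$
We call $u$ *one-dimensional* if it depends only on $y$. Gibbons' conjecture for (P) is the assertion that every solution is one-dimensional.

### Previously known results

For $p=2$ the conjecture was proved independently by Barlow, Bass and Gui [BBG], Berestycki, Hamel and Monneau [BHM], and Farina [F1]. The standard hypothesis is that $f$ is Lipschitz and nonincreasing near $\pm1$. See [F2] for certain discontinuous nonlinearities and [FV] for an abstract framework.

For $p\ne2$, Esposito, Farina, Montoro and Sciunzi [EFMS] proved that $u=u(y)$ and $u_y>0$ when $\frac{2N+2}{N+2}<p<2$ and
$$
f\in C^1([-1,1]),\qquad f(\pm1)=0,\qquad f'(\pm1)<0,\qquad f\text{ has finitely many zeros}. \tag{$h_f$}
$$
Le treated equations with a gradient term in [L1], and recently extended the theorem of [EFMS] to $\frac32<p<2$ in [L2]. The latter paper also gives a version, based on his earlier sliding argument, under a weaker structural condition that does not require differentiability at $\pm1$. These results use a strong comparison principle across critical points, which according to [L2] is open for $p\le\frac32$.

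Birindelli and Demengel [BD] treated related singular and degenerate operators, assuming that $|\nabla u|$ is bounded below on slabs. They suggested that symmetry might fail without this assumption.

### New results

Put $W(s)=-\int_{-1}^sf$, so that the equation reads $\Delta_pu=W'(u)$. A *layer* is a connected component $(a,b)$ of $\{s\in(-1,1):W(s)>0\}$. Its *width* is
$$
\ell=\int_a^b\big(p'W(s)\big)^{-1/p}\,ds\in(0,\infty].
$$

**Theorem 1.** *Let $1<p<\infty$, let $f$ be continuous, and let $u$ solve* (P). *Then $u$ is one-dimensional in each of the following cases:*

* (a) *every layer has infinite width (in this case also $u_y\ge0$);*
* (b) *$N\le3$;*
* (c) *$u_y\ge0$ in $\mathbb R^N$.*

**Corollary 2.** *Suppose that $f(s)=O(|s-c|^{p-1})$ as $s\to c$, for each zero $c$ of $f$. This holds, for example, if $1<p\le2$ and $f$ is Lipschitz. Then, in every dimension, any solution of* (P) *is one-dimensional, satisfies $u_y>0$, and is unique up to translation.*

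**Theorem 3.** *Let $N\ge4$, and suppose that* (P) *has a solution. Assume there is a layer $(a,b)$ of finite width such that $W|_{[a,b]}$ is monotone near $a$ or near $b$. Then* (P) *has a solution that is not one-dimensional.*

**Corollary 4.** *Suppose that* (P) *has a solution.*

1. *If $f$ has finitely many zeros, then all solutions are one-dimensional if and only if $N\le3$ or every layer has infinite width.*
2. *If $f$ satisfies $(h_f)$, then all solutions are one-dimensional if and only if $p\le2$ or $N\le3$.*

Corollary 2 covers the range $1<p\le\frac32$. For $p\le 2$ and Lipschitz $f$, it also removes every assumption on the zero set of $f$ and on its behaviour near $\pm1$. To our knowledge, the removal of monotonicity near $\pm1$ is new even for $p=2$ and smooth $f$. Corollary 4 settles the symmetry question of [EFMS] for all $p$ and $N$. It applies to $f(u)=u-u^3$, for which (P) is solvable for every $p$.

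For $W(s)=(1-s^2)^\gamma$ with $\gamma>1$, Corollary 4 shows that symmetry holds exactly when $\gamma\ge p$ or $N\le3$. So the exponent $p-1$ in Corollary 2 is optimal.

One case is not decided here: $N\ge4$, there are layers of finite width, and $f$ changes sign infinitely often near both ends of each of them.

### Method

Let $g$ be the one-dimensional profile of a layer, and write $u=g(z)$ within that layer. We show that $|\nabla z|\le1$ and that $z-y$ is bounded. A monotonicity formula weighted by a quadratic function of $z-y$ then forces $z-y$ to be constant. The strong maximum principle is used only where the gradient does not vanish.

The gradient bound goes back to Modica [M1] and, for quasilinear equations, to Caffarelli, Garofalo and Segala [CGS]. We prove it for continuous $f$ by a two-point argument in the spirit of Andrews and Xiong [AX]. We also use Hamiltonian identities as in Gui [G]. Our weighted formula builds on Modica's monotonicity formula [M2], with the Gaussian kernel and the distance-like function $z$ used by Ilmanen [I].

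The counterexamples are modelled on catenoids, which lie in a slab when $N\ge4$. Liu, Wang and Wei [LWW] constructed catenoid-type solutions of a free boundary problem by a mountain pass argument. Our construction adds a dilation variable to the functional, an idea due to Jeanjean [J].

## 2. Preliminaries

We use three standard results.

* **Regularity** [DB, T, Li]. A bounded weak solution of $\Delta_pu=F\in L^\infty$ satisfies interior $C^{1,\vartheta}$ estimates, for some $\vartheta>0$, depending only on $N$, $p$, $\|u\|_\infty$, $\|F\|_\infty$ and the distance to the boundary. On a smooth bounded domain, it is $C^1$ up to the boundary if its Dirichlet data have Hölder continuous gradient. In particular, the entire solutions of $\Delta_pu=W'(u)$ with $|u|\le1$ have uniformly bounded gradients and form a compact subset of $C^1_{\rm loc}$.
* **Strong maximum principle** [GT, Theorem 8.19]. Let $A$ be bounded and uniformly elliptic and let $B$ be bounded. A $C^1$ weak solution of $\operatorname{div}(A\nabla\zeta)+B\cdot\nabla\zeta\ge0$ in a ball that attains an interior maximum is constant.
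* **Mountain pass theorem** [AR; W, Chapter 2]. Let $J$ be a $C^1$ functional on a Banach space satisfying the Palais–Smale condition. If its minimax value over the paths joining two points exceeds its values at both points, then this value is critical.

**Lemma 5.** *Let $z_1,z_2$ be $C^1$ weak solutions of $\Delta_pz_i=F_i$ near $x_0$, with $F_i$ continuous. Suppose that $z_1-z_2$ has a local maximum at $x_0$ and that $\nabla z_1(x_0)\neq0$.*

1. *If $F_1-F_2\ge-C|\nabla(z_1-z_2)|$ near $x_0$, then $z_1-z_2$ is constant near $x_0$.*
2. *In any case, $F_1(x_0)\le F_2(x_0)$.*

*Proof.* Near $x_0$, both gradients are close to the same nonzero vector. By the mean value formula, $\zeta=z_1-z_2$ therefore solves $\operatorname{div}(A\nabla\zeta)=F_1-F_2$ with $A$ bounded and uniformly elliptic. Part 1 follows from the strong maximum principle, with $B=C\nabla\zeta/|\nabla\zeta|$ where $\nabla\zeta\neq0$ and $B=0$ elsewhere. If $F_1(x_0)>F_2(x_0)$, part 1 gives $\nabla z_1=\nabla z_2$ near $x_0$. Then $F_1=F_2$ there, a contradiction. ∎

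Let $k>0$ be a $C^1$ function on an interval, and let $Z_k$ be a primitive of $1/k$. Test $\Delta_pu=W'(u)$ with $k(u)^{1-p}\varphi$. On any open set where $u$ takes values in that interval, we find that $z=Z_k(u)$ solves
$$
\Delta_pz=k(u)^{1-p}\Big[W'(u)-\big(k^p/p'\big)'(u)\,|\nabla z|^p\Big]. \tag{1}
$$

**Lemma 6.** *Let $W_0=W-\min_{[-1,1]}W$. Every entire solution with $|u|\le1$ satisfies $|\nabla u|^p\le p'W_0(u)$.*

*Proof.* Fix $\varepsilon>0$. For small $\delta>0$, the problem
$$
P'(s)=-\delta s\,\big(p'(W_0(s)+P(s))\big)^{1/p'},\qquad P(-1)=\varepsilon,
$$
has a solution on $[-1,1]$ with $\varepsilon/2\le P\le2\varepsilon$. Put $k=(p'(W_0+P))^{1/p}$ and $z=Z_k(u)$. At points where $|\nabla z|=1$, the right side of (1) equals $\delta u$.

Suppose that
$$
\sup_{x,\tilde x}\big(z(x)-z(\tilde x)-|x-\tilde x|\big)>0.
$$
Since $z$ is bounded, $|x-\tilde x|$ is bounded along a maximizing sequence. Replacing $u$ by a limit of translates, we may assume that the supremum is attained at a pair $(x_0,\tilde x_0)$. Then $u(x_0)>u(\tilde x_0)$ and
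$$
\nabla z(x_0)=\nabla z(\tilde x_0)=\frac{x_0-\tilde x_0}{|x_0-\tilde x_0|}.
$$
The function $z(x)-z(x-x_0+\tilde x_0)$ has a maximum at $x_0$. Lemma 5 gives $\delta u(x_0)\le\delta u(\tilde x_0)$, a contradiction.

Hence $z$ is $1$-Lipschitz, so $|\nabla u|^p\le p'(W_0(u)+2\varepsilon)$. Let $\varepsilon\to0$. ∎

Define the energy density and the stress tensor by
$$
e=\tfrac1p|\nabla u|^p+W(u),\qquad T=e\,\mathrm{Id}-|\nabla u|^{p-2}\nabla u\otimes\nabla u .
$$
Expressions such as $|\nabla u|^{p-2}u_{x_i}u_{x_j}$ are set to zero where $\nabla u=0$, which makes them continuous.

**Lemma 7.** *If $u\in C^1$ solves $\Delta_pu=W'(u)$ in an open set, then $\int T:DV=0$ for every Lipschitz vector field $V$ compactly supported in that set.*

*Proof.* By approximation we may take $V$ smooth. The function $u$ minimizes the convex functional $v\mapsto\int\frac1p|\nabla v|^p+W'(u)v$ under compactly supported perturbations. Insert $v=u\circ(\mathrm{id}+tV)^{-1}$ and differentiate at $t=0$. After a change of variables, the first term gives
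$$
\int\tfrac1p|\nabla u|^p\operatorname{div}V-|\nabla u|^{p-2}\nabla u\otimes\nabla u:DV .
$$
The second gives $-\int W'(u)\nabla u\cdot V=\int W(u)\operatorname{div}V$. ∎

Let $\kappa_t(x')=(4\pi t)^{-n/2}\exp(-|x'|^2/4t)$. For an entire solution with $|u|\le 1$, the tensor $T$ is bounded, so we may take $V=\chi(y)\kappa_t(x')e_N$ with $\chi\in C_c^\infty(\mathbb R)$. Since $\|\nabla\kappa_t\|_{L^1}\le Ct^{-1/2}$, this gives
$$
\Big|\int_{\mathbb R^n}\big(T_{NN}(x',y_1)-T_{NN}(x',y_2)\big)\kappa_t(x')\,dx'\Big|\le C\,|y_1-y_2|\,t^{-1/2}. \tag{2}
$$

**Lemma 8.** *Let $u$ solve* (P). *Then $W\ge0$, $W(\pm1)=0$, $W'$ vanishes at every zero of $W$, and*
$$
|\nabla u|^p\le p'W(u). \tag{3}
$$
*For every layer $(a,b)$, the truncation $v=\min\{\max\{u,a\},b\}$ is an entire $C^1$ solution of $\Delta_pv=W'(v)$.*

*Proof.* Translates of $u$ along any sequence with $y\to\pm\infty$ converge to $\pm1$ in $C^1_{\rm loc}$. Hence $W'(\pm1)=0$, and $\nabla u\to0$ uniformly as $|y|\to\infty$.

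Let $c$ be a zero of $W_0$. Then $W'(c)=0$, whether or not $c$ is an endpoint of $[-1,1]$. By Lemma 6, $\nabla u=0$ on $\{u=c\}$, so $\min\{u,c\}\in C^1$. Test the equation with $\chi_\varepsilon(u)\varphi$, where $\chi_\varepsilon(s)=\min\{1,(c-s)_+/\varepsilon\}$. By Lemma 6, the term containing $\chi_\varepsilon'$ is bounded by
$$
C\varepsilon^{-1}\sup_{|s-c|\le\varepsilon}W_0(s)=o(1).
$$
Thus $\min\{u,c\}$ is a solution. The same argument applies to $\max\{u,c\}$ and to successive truncations at zeros of $W_0$.

Apply (2) to $\min\{u,c\}$. Let $t\to\infty$, and then $y_1\to-\infty$ and $y_2\to+\infty$. We obtain $W(c)=W(-1)=0$, so $W=W_0$. The same argument applied to $u$ gives $W(1)=0$. The endpoints of a layer are therefore zeros of $W_0$, and all the assertions follow. ∎

By (3), $\nabla u=0$ wherever $W(u)=0$. It therefore suffices to prove the conclusions of Theorem 1 for each truncation $v$.

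## 3. Trapping a layer between two planar profiles

Fix a solution of (P), a layer $(a,b)$, and the corresponding truncation $v$. It tends uniformly to $a$ as $y\to-\infty$ and to $b$ as $y\to+\infty$.

Put $h=(p'W)^{1/p}$, and let $Z:(a,b)\to(\alpha,\beta)$ be a primitive of $1/h$. Thus $\beta-\alpha=\ell$. Let $g=Z^{-1}$, extended by $a$ to the left of $\alpha$ and by $b$ to the right of $\beta$ when these are finite. Then $g\in C^1(\mathbb R)$, $g'=h(g)$ and $((g')^{p-1})'=W'(g)$. Define
$$
w=p'W(g)=(g')^p,\qquad \sigma=\int_{\mathbb R}w=\int_a^bh^{p-1}\in(0,\infty).
$$

Set $Z(a)=\alpha$, $Z(b)=\beta$ and $z=Z(v)$. By (3), the functions $Z(\min\{\max\{v,a+\varepsilon\},b-\varepsilon\})$ are $1$-Lipschitz. They converge pointwise to $z$, which is finite somewhere. Hence **$z$ is finite and $1$-Lipschitz on $\mathbb R^N$**, and $v=g(z)$. Put
$$
\Omega=\{a<v<b\},\qquad \phi=z-y .
$$
By (1),
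$$
\Delta_pz=h(v)^{1-p}\,W'(v)\,(1-|\nabla z|^p)\quad\text{in }\Omega. \tag{4}
$$

Let $\mathcal V$ be the closure in $C^1_{\rm loc}$ of the set of horizontal translates of $v$. It is compact and invariant under horizontal translations. Its elements have all the properties just listed, and they converge to $a$ and $b$ at a common uniform rate.

**Lemma 9.** *There are real numbers $m\le M$ such that*
$$
m\le Z(\tilde v)-y\le M\quad\text{on }\{a<\tilde v<b\},\qquad\text{for every }\tilde v\in\mathcal V.
$$
*For each $c\in\{m,M\}$, some $\tilde v\in\mathcal V$ equals $g(y+c)$ on $S_c=\{x:\alpha<y+c<\beta\}$.*

*Proof.* For $s\in(a,b)$ let
$$
Y(s)=\min\{y:\ \tilde v(0,y)=s\text{ for some }\tilde v\in\mathcal V\}.
$$
By compactness and the uniform limits, the minimum exists and $Y$ is lower semicontinuous. By translation invariance,
$$
y\ge Y(\tilde v(x',y))\qquad\text{whenever }\tilde v\in\mathcal V\text{ and }a<\tilde v(x',y)<b. \tag{5}
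$$

We claim that $Z-Y$ is constant. Fix $a<s<s'<b$. Vertically below a point where $\tilde v=s'$ there is a point where $\tilde v=s$. Since $Z(\tilde v)$ is $1$-Lipschitz,
$$
Y(s')-Y(s)\ge Z(s')-Z(s). \tag{6}
$$
In particular $Y$ is increasing, so it has a finite derivative outside a null set $\mathcal N$. As $W$ is Lipschitz, $W(\mathcal N)$ is also null.

Choose $0<\varepsilon<\min_{[s,s']}W$ with $\varepsilon\notin W(\mathcal N)$. Let $s_0$ be the largest point of $(a,s)$ where $W=\varepsilon$. Then $Y'(s_0)$ exists and is finite, and $W\ge\varepsilon$ on $[s_0,s']$. For $\delta>0$, define $k>0$ on $[s_0,s']$ by
$$
k(\tau)^p/p'=W(\tau)-\varepsilon+\delta(b-\tau).
$$
Take $\delta$ so small that $1/k(s_0)>Y'(s_0)$. The upper semicontinuous function $Z_k-Y$ then attains its maximum over $[s_0,s']$ at a point $s_*>s_0$.

Suppose that $s_*<s'$. Put $x_*=(0,Y(s_*))$, and choose $\tilde v\in\mathcal V$ with $\tilde v(x_*)=s_*$. By (5), near $x_*$ we have
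$$
Z_k(\tilde v)-y\le (Z_k-Y)(\tilde v)\le(Z_k-Y)(s_*),
$$
with equality at $x_*$. So the gradient of $Z_k(\tilde v)$ at $x_*$ is $e_N$, and the right side of (1) there equals $\delta k(s_*)^{1-p}>0$. Since $\Delta_py=0$, this contradicts Lemma 5.

Hence $s_*=s'$, and therefore
$$
Y(s')-Y(s)\le\int_s^{s'}\frac1k\le\int_s^{s'}\big(p'(W-\varepsilon)\big)^{-1/p}.
$$
Letting $\varepsilon\to0$ gives equality in (6). Thus $Z-Y$ equals a constant $M$.

By (5), $Z(\tilde v)-y\le M$ on $\{a<\tilde v<b\}$ for every $\tilde v\in\mathcal V$. Equality holds at some point for some $\tilde v$. For this $\tilde v$, the set $\{x\in S_M:\tilde v(x)=g(y+M)\}$ is nonempty and relatively closed in $S_M$. It is also open, by Lemma 5(1) and (4), because $|1-|\zeta|^p|\le p|\zeta-e_N|$ for vectors with $|\zeta|\le1$. So it equals $S_M$.

The statements about $m$ follow by applying the same argument to $-v(x',-y)$, with potential $W(-s)$. ∎

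From now on, $e$ and $T$ are computed from $v$. They vanish outside $\Omega$. By (3) and Lemma 9,
$$
0\le e\le w(z)\le w^*(y):=\max_{[y+m,\,y+M]}w,\qquad\text{and}\qquad w^*\in L^1(\mathbb R). \tag{7}
$$
Indeed, $w^*(y)\le w(y+m)+\int_{y+m}^{y+M}|w'|$, and both $w$ and $w'=p'W'(g)g'$ are integrable.

## 4. Proof of Theorem 1

On $\Omega$ write $q=|\nabla z|\le1$, and abbreviate $w(z)$ to $w$. Put
$$
\xi=W(v)-\frac{|\nabla v|^p}{p'}=\frac{w\,(1-q^p)}{p'}\ge0,\qquad d=|\nabla v|^{p-2}|\nabla_{x'}v|^2,\qquad X=-Te_N .
$$
Since $e-|\nabla v|^p=\xi$, we have $T\nabla z=\xi\nabla z$ and $T_{NN}=\xi+d$. Consequently
$$
T\nabla\phi=\xi\nabla z+X,\qquad G:=X\cdot\nabla\phi=\xi\,(1-z_y)+d\ge0. \tag{8}
$$
We extend $\xi$, $d$, $X$ and $G$ by zero outside $\Omega$. Lemma 7 gives $\operatorname{div}X=0$ in $\mathbb R^N$.

The function $\phi$ is Lipschitz on $\mathbb R^N$ and bounded on $\Omega$, while $|T|\le Cw^*\mathbf 1_\Omega$. The test functions used below are therefore admissible, by a cutoff and dominated convergence.

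### Case (b)

The horizontal part of $X$ is $X'=|\nabla v|^{p-2}v_y\nabla_{x'}v$, so $|X'|^2\le|\nabla v|^pd\le w^*G$. Test $\operatorname{div}X=0$ with $\phi\,\eta(x')^2$, where $\eta\in C_c^\infty(\mathbb R^n)$. By (7),
$$
\int G\eta^2=-2\int\phi\,\eta\,X'\cdot\nabla\eta\le C\Big(\int G\eta^2\Big)^{1/2}\Big(\int_{\mathbb R^n}|\nabla\eta|^2\Big)^{1/2}.
$$
If $n\le2$, we can choose $\eta$ equal to $1$ on any given ball with $\int|\nabla\eta|^2$ arbitrarily small. Hence $G=0$, so $d=0$ and $\nabla_{x'}v=0$. This proves case (b).

### Cases (a) and (c)

We will show that $m=M$.

**Lemma 10.** *If $\ell=\infty$ or $v_y\ge0$, then $\displaystyle\limsup_{t\to\infty}\int_{\mathbb R^N}e\,\kappa_t(x')\,dx\le\sigma$.*

*Proof.* Put $\bar e(x')=\int e\,dy$ and $\bar T(x')=\int T_{NN}\,dy$. Since $T_{NN}\to0$ uniformly as $|y|\to\infty$, (2) shows that $\int T_{NN}(x',y)\kappa_t\,dx'\to0$ as $t\to\infty$, for each $y$. As $0\le T_{NN}\le w^*$, dominated convergence gives
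$$
\int\bar T\kappa_t\,dx'\to0. \tag{9}
$$

We claim that $\bar T(x_j')\to0$ implies $\bar e(x_j')\to\sigma$. Passing to a subsequence, assume that $v(\cdot+(x_j',0))\to\tilde v\in\mathcal V$. For $\tilde v$, the quantity $T_{NN}=\xi+d$ vanishes on the line $x'=0$. Thus $\gamma=\tilde v(0,\cdot)$ satisfies $|\gamma'|=|\nabla\tilde v(0,\cdot)|=h(\gamma)$. By (7) and dominated convergence, $\bar e(x_j')\to\int h(\gamma)^p\,dy$.

We check that $\gamma'\ge0$. This is clear if $v_y\ge0$. Otherwise $\ell=\infty$; suppose that $\gamma'(y_0)<0$. Then $(Z(\gamma))'=-1$ on the component of $\{a<\gamma<b\}$ containing $y_0$. This interval is bounded by Lemma 9. Across it, $\gamma$ decreases from $b$ to $a$, so its length is $\ell$, a contradiction.

Hence $\int h(\gamma)^p=\int h(\gamma)^{p-1}\gamma'=\sigma$, which proves the claim. Since $\bar e$ is bounded, for each $\varepsilon>0$ there is $C_\varepsilon$ with $\bar e\le\sigma+\varepsilon+C_\varepsilon\bar T$ on $\mathbb R^n$. Now use (9). ∎

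For $c\in\{m,M\}$ and $x_0'\in\mathbb R^n$, define
$$
\Lambda=2^p(p-1)(M-m)^2,\qquad \Psi_c(s)=\Lambda+(s-c)^2,
$$
$$
I_c(t,x_0')=\int_{\mathbb R^N}\Psi_c(\phi)\,e\,K\,dx,\qquad K=\kappa_t(x'-x_0')\exp(-y^2/4t).
$$

**Lemma 11 (weighted monotonicity formula).** *There is a constant $C$, independent of $t$ and $x_0'$, such that $\partial_tI_c\ge-Ct^{-2}$ for all $t>0$.*

*Proof.* The bound (7) is invariant under horizontal translations, so we may take $x_0'=0$. Write $\Psi=\Psi_c(\phi)$ and $\Psi'=\Psi_c'(\phi)$. On $\Omega$ put $\nu=\nabla z/q$, with $\nu=0$ where $q=0$, and
$$
A=\frac{\nu\cdot\nabla K}{K}=-\frac{\nu\cdot x}{2t}.
$$
We have
$$
T=e\,\mathrm{Id}-wq^p\,\nu\otimes\nu,\qquad \partial_tK=\Delta K+\frac K{2t},\qquad D^2K=\frac{\nabla K\otimes\nabla K}{K}-\frac K{2t}\mathrm{Id}.
$$
Since $e-wq^p=\xi$, it follows that
$$
T:D^2K=e\,\partial_tK-\Big(\frac\xi{2t}+wq^pA^2\Big)K .
$$
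Apply Lemma 7 with $V=\Psi\nabla K$, and test $\operatorname{div}X=0$ with $\Psi'K$. By (8), these give
$$
0=\int\Psi\,T:D^2K+\Psi'\xi qAK+\Psi'X\cdot\nabla K,\qquad \int\Psi'X\cdot\nabla K=-2\int GK .
$$
Therefore
$$
\partial_tI_c=\int_\Omega\Big[\frac{\Psi\xi}{2t}+\Psi wq^pA^2-\Psi'\xi qA+2G\Big]K\,dx. \tag{10}
$$

On $\Omega$ we have $|\Psi'|\le B:=2(M-m)$. Also $G\ge\xi(1-q)$ and $\xi\le(p-1)w(1-q)$, so $\xi^2\le(p-1)wG$.

Where $q\ge\frac12$, the bracket in (10) is nonnegative, because
$$
|\Psi'\xi qA|\le B|A|\sqrt{(p-1)wG}\le G+\tfrac14(p-1)B^2wA^2\le G+\Lambda wq^pA^2 .
$$
Where $q<\frac12$, we have $2G\ge\xi$, so the bracket is at least
$$
-\xi\,(B|A|-1)_+\ge-w^*B^4A^4\ge-Cw^*(y)\,|x|^4t^{-4}.
$$
Finally, $|x|^4K\le Ct^2\kappa_{2t}(x')$ and $w^*\in L^1(\mathbb R)$. Integrating proves the lemma. ∎

The function $I_c$ is bounded by (7), and $I_c-C/t$ is nondecreasing in $t$. So $I_c$ has a limit $I_c^\infty$ as $t\to\infty$. This limit does not depend on $x_0'$, because $\|\kappa_t(\cdot-x_0')-\kappa_t\|_{L^1}\to0$. Thus
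$$
I_c^\infty\ge I_c(t,x_0')-C/t\qquad\text{for all }t>0,\ x_0'\in\mathbb R^n.
$$

Let $\{c,c'\}=\{m,M\}$. By Lemma 9, there are points $x_j'$ such that $v(\cdot+(x_j',0))\to g(y+c')$ in $C^1_{\rm loc}(S_{c'})$. Take $x_0'=x_j'$ and apply Fatou's lemma on $S_{c'}$:
$$
I_c^\infty\ge\big(\Lambda+(M-m)^2\big)\int_{\mathbb R}g'(y+c')^p\exp(-y^2/4t)\,dy-\frac Ct .
$$
Letting $t\to\infty$ gives $I_c^\infty\ge\sigma\big(\Lambda+(M-m)^2\big)$ for both choices of $c$.

On the other hand, $\Psi_m+\Psi_M\le2\Lambda+(M-m)^2$ on $[m,M]$. By Lemma 10,
$$
2\sigma\big(\Lambda+(M-m)^2\big)\le I_m^\infty+I_M^\infty\le\sigma\big(2\Lambda+(M-m)^2\big).
$$
Hence $M=m$. So $z=y+M$ in $\Omega$, while $\nabla v=0$ outside $\Omega$. It follows that $v$ is a nondecreasing function of $y$ alone, and
$$
v=g(y+M)\quad\text{in }\mathbb R^N. \tag{11}
$$
This completes the proof of Theorem 1. ∎

## 5. Solutions that are not one-dimensional

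**Proposition 12.** *Let $n\ge3$. Let $W\in C^1([a,b])$ be positive in $(a,b)$, with $W=W'=0$ at $a$ and $b$. Assume that $\ell<\infty$ and that $W$ is nondecreasing near $a$. Then there are $H>0$ and an entire $C^1$ solution $u:\mathbb R^N\to[a,b]$ of $\Delta_pu=W'(u)$ that equals $b$ for $|y|\ge H$ and is not one-dimensional.*

*Proof.* Extend $W$ by zero outside $[a,b]$. Define $h$, $g$ and $\sigma$ as in Section 3, with $(\alpha,\beta)=(0,\ell)$. Choose $a<s_1<s_2<b$ such that $W$ is nondecreasing on $[a,s_2]$ and $\varepsilon_1:=W(s_1)<W(s_2)$. Put
$$
\omega_\varepsilon=\big(p'(W-\varepsilon)_+\big)^{1/p'},\qquad \Gamma(s)=\int_a^s\omega_{\varepsilon_1},
$$
$$
\lambda=\max\{2p'\ell,\ 2\sigma/\varepsilon_1\},\qquad \psi_0=\lambda\,\Gamma(s_2)>0,\qquad H=\lambda+\ell+1 .
$$
The function $U(y)=g(|y|-\lambda)$ is a solution. It equals $a$ for $|y|\le\lambda$ and $b$ for $|y|\ge H-1$, and $\int\frac1p|U'|^p+W(U)\,dy=2\sigma$. Its derivative is Hölder continuous, since $|U'|^{p-2}U'$ is Lipschitz.

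Let $r=|x'|$ and $Q_R=\{r<R,\ |y|<H\}$. Let $\mathcal X_R$ be the subspace of $W_0^{1,p}(Q_R)$ consisting of functions of $(r,y)$. For $u\in U+\mathcal X_R$ with $u\ge U$, define
$$
E(r)=\int_{-H}^H\Big(\tfrac1p|\nabla u|^p+W(u)\Big)dy-2\sigma,\qquad \psi(r)=\int_{-H}^H\big(\Gamma(u)-\Gamma(U)\big)\,dy .
$$
The function $\psi$ is nonnegative and locally absolutely continuous on $(0,R]$, and $\psi(R)=0$.

**Step 1: an energy inequality.** We show that for almost every $r$ with $\psi(r)\le\psi_0$,
$$
E(r)\ge\tau|\psi'(r)|-2\sigma\tau^2\qquad\text{for all }\tau\in[0,1]. \tag{12}
$$
In particular, $E(r)\ge0$ for these $r$.

Since $\psi(r)\le\psi_0$, the set $\{|y|<\lambda:u(r,y)>s_2\}$ has measure at most $\lambda$. So $\{y:u(r,y)\le s_2\}$ has measure at least $\lambda$. Let
$$
\mu=\min_yu(r,y),\qquad\varepsilon=W(\min\{\mu,s_1\})\le\varepsilon_1.
$$
Wherever $u(r,y)\le s_2$, we have $W(u)\ge\varepsilon$. Hence $\int W(u)\,dy\ge\lambda\varepsilon+\int(W(u)-\varepsilon)_+\,dy$. We use Young's inequality, and then $|\nabla u|\ge\sqrt{1-\tau^2}\,|u_y|+\tau|u_r|$ and $\omega_\varepsilon\ge\omega_{\varepsilon_1}$, to get
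$$
E+2\sigma\ge\lambda\varepsilon+\int\omega_\varepsilon(u)|\nabla u|\,dy\ge\sqrt{1-\tau^2}\Big[\lambda\varepsilon+\int\omega_\varepsilon(u)|u_y|\,dy\Big]+\tau|\psi'| .
$$

It suffices to show that the bracket is at least $2\sigma$. If $\mu\ge s_1$, this follows from $\lambda\varepsilon_1\ge2\sigma$. If $\mu<s_1$, then $\omega_\varepsilon=0$ on $[a,\mu]$. Moreover, on $(a,b)$,
$$
\omega_\varepsilon=h^{p-1}(1-\varepsilon/W)_+^{1/p'}\ge h^{p-1}-p'\varepsilon/h .
$$
Since $u(r,\pm H)=b$, we obtain
$$
\int\omega_\varepsilon(u)|u_y|\,dy\ge2\int_a^b\omega_\varepsilon\ge2\sigma-2p'\ell\varepsilon\ge2\sigma-\lambda\varepsilon .
$$
This proves (12).

Now suppose that $\psi\le\psi_0$ on $[\rho,R]$, where $\rho>0$, and let $\tau_0\in[0,1]$. Use (12) with $\tau=\tau_0(\rho/r)^{n-1}$. Because $n\ge3$, we have $\int_\rho^\infty r^{1-n}dr\le\rho^{2-n}$, and so
$$
\int_\rho^RE\,r^{n-1}dr\ge\tau_0\rho^{n-1}\psi(\rho)-2\sigma\tau_0^2\rho^n. \tag{13}
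$$

**Step 2: the functional.** Define
$$
\widetilde W(y,s)=\begin{cases}W(s),& s\ge U(y),\\ W(U(y))+W'(U(y))\,(s-U(y)),& s<U(y).\end{cases}
$$
Then $\partial_s\widetilde W=W'(\max\{s,U\})$ is bounded and continuous. For $u\in U+\mathcal X_R$ put
$$
\mathcal F_R(u)=\int_0^R\Big[\int_{-H}^H\Big(\tfrac1p|\nabla u|^p+\widetilde W(y,u)\Big)dy-2\sigma\Big]r^{n-1}dr,
$$
$$
D(r)=\int_{-H}^H|\nabla u|^{p-2}u_r^2\,dy .
$$
Since $\mathcal F_R(U)=0$, we have $\mathcal F_R(u)=\mathcal F_R(\max\{u,U\})+\mathcal F_R(\min\{u,U\})$. The last term is nonnegative, by convexity of $|\cdot|^p$ and the equation for $U$. Thus
$$
\mathcal F_R(u)\ge\mathcal F_R(\max\{u,U\}). \tag{14}
$$

Fix a large number $L$. To $(\zeta,\theta)\in\mathcal X_1\times\mathbb R$ associate
$$
R=L\exp\theta,\qquad u(x',y)=U(y)+\zeta(x'/R,y),\qquad J(\zeta,\theta)=\mathcal F_R(u)+2\cosh\theta .
$$
Changing variables to $Q_1$ shows that $J$ is $C^1$ and that
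$$
\partial_\theta J=n\mathcal F_R(u)-\int_0^RD\,r^{n-1}dr+2\sinh\theta.
$$
Hence
$$
nJ-\partial_\theta J=\int_0^RD\,r^{n-1}dr+(n-1)\frac RL+(n+1)\frac LR. \tag{15}
$$

We verify the Palais–Smale condition. Let $(\zeta_j,\theta_j)$ be a Palais–Smale sequence. By (15), $\theta_j$ is bounded. By Poincaré's inequality and the linear growth of $\widetilde W$, so is $\zeta_j$. Along a subsequence, $\theta_j\to\theta$, and $\zeta_j\to\zeta$ weakly in $\mathcal X_1$ and strongly in $L^p$.

The derivative $\partial_\zeta J$ is continuous in $\theta$, uniformly for $\zeta$ in bounded sets. So $\langle\partial_\zeta J(\zeta_j,\theta),\zeta_j-\zeta\rangle\to0$. The potential term in this expression tends to zero. The functions $u_j$ and $u$ associated with $(\zeta_j,\theta)$ and $(\zeta,\theta)$ therefore satisfy
$$
\int|\nabla u_j|^{p-2}\nabla u_j\cdot\nabla(u_j-u)\to0.
$$
By convexity, $\limsup\|\nabla u_j\|_p\le\|\nabla u\|_p$. Uniform convexity of $L^p$ gives strong convergence.

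**Step 3: the mountain pass.** Let $\rho_0=\psi_0/(8\sigma)$. Define $u_1=b$ for $r\le R_1$ and $u_1=U$ for $r\ge R_1+1$, with linear interpolation in $r$ in between. Fix $R_1>\max\{\rho_0,1\}$ so large that, for all $L>R_1+1$,
$$
\mathcal F_L(u_1)\le-\frac{2\sigma}nR_1^n+CR_1^{n-1}<0 .
$$
Let $(\zeta_1,0)$ correspond to $u_1$. Then $J(\zeta_1,0)<2=J(0,0)$. On the segment joining these two points, $J\le C_1$ with $C_1$ independent of $L$.

For any $(\zeta,\theta)$, compute $\psi$ from $\max\{u,U\}$, extend it by zero for $r>R$, and put $\Phi=\max_{r\ge\rho_0}\psi(r)$. The function $\Phi$ is continuous on $\mathcal X_1\times\mathbb R$. Indeed, $\Gamma$ is Lipschitz, and $\mathcal X_1$ embeds continuously in $C([\delta,1];L^p(-H,H))$ for each $\delta\in(0,1)$.

We have $\Phi(0,0)=0$ and $\Phi(\zeta_1,0)\ge2\lambda\Gamma(b)>\psi_0$. So every path joining these points contains a point where $\Phi=\psi_0$. At such a point, choose $\rho\ge\rho_0$ with $\psi(\rho)=\psi_0$. For the function $\max\{u,U\}$, we use $E\ge-2\sigma$ on $(0,\rho_0)$, $E\ge0$ on $(\rho_0,\rho)$, and (13) with $\tau_0=(\rho_0/\rho)^{n-1}$. Together with (14), this gives
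$$
\mathcal F_R(u)\ge\rho_0^{n-1}(\psi_0-4\sigma\rho_0)=:c_0>0 .
$$

The mountain pass theorem now provides a critical point with $2+c_0\le J\le C_1$. Denote its function and radius by $u_L$ and $R_L$. By (15),
$$
\int_0^{R_L}D\,r^{n-1}dr\le nC_1,\qquad R_L\to\infty\ \text{ as }L\to\infty. \tag{16}
$$
Also $u_L\ne U$, since otherwise $\partial_\theta J=0$ would give $\theta=0$ and $J=2$.

Averaging test functions over rotations of $x'$ shows that $\Delta_pu_L=W'(\max\{u_L,U\})$ in $Q_{R_L}$. Subtracting the equation for $U$ and testing with $(U-u_L)_+$ gives $u_L\ge U$. Testing with $(u_L-b)_+$ gives $u_L\le b$. In particular, $u_L=b$ for $|y|\ge H-1$.

Extended by $b$, the function $u_L$ therefore solves $\Delta_pu_L=W'(u_L)$ in the cylinder $\{r<R_L\}$. It is $C^1$ up to the boundary, by boundary regularity with data $U$ in a smooth bounded subdomain of the cylinder containing $Q_{R_L}$.

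**Step 4: estimates independent of $L$.** Let $E$, $D$ and $\psi$ now refer to $u_L$, and write $R=R_L$. These functions are continuous on $[0,R]$, and $D(0)=0$ by radial symmetry.

Since $T=0$ for $|y|\ge H-1$, Lemma 7 applies to $V=\chi(r)r^{-n}(x',0)$ with $\chi\in C_c^\infty(0,R)$. It gives $\int_0^R\big[(E-D)\chi'+\frac{n-1}rD\chi\big]dr=0$, that is,
$$
(E-D)'=\frac{n-1}r\,D\ge0. \tag{17}
$$
On $r=R$ we have $u_L=U$ and $\partial_yu_L=U'$. Convexity of $s\mapsto\frac1p(s^2+U'^2)^{p/2}$ gives there
$$
\tfrac1p|\nabla u_L|^p-|\nabla u_L|^{p-2}(\partial_ru_L)^2\le\tfrac1p|U'|^p .
$$
So $(E-D)(R)\le0$, and by (17),
$$
E\le D\quad\text{on }[0,R]. \tag{18}
$$

Suppose that $\psi\le\psi_0$ on all of $[0,R]$. Then $(E-D)(0)=E(0)\ge0$ by (12) and continuity. By (17) and (18), $D\equiv0$. Hence $u_L=U$, which is false.

There is therefore a largest $\rho_L\in(0,R)$ with $\psi(\rho_L)=\psi_0$, and $\psi\le\psi_0$ on $[\rho_L,R]$. Apply (13) with $\tau_0=\rho^{-n/2}$, and use (16) and (18). We obtain
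$$
\psi(\rho)\le(nC_1+2\sigma)\,\rho^{1-n/2}\qquad\text{for }\max\{\rho_L,1\}\le\rho\le R_L. \tag{19}
$$
Since $n\ge3$ and $\psi(\rho_L)=\psi_0$, the radii $\rho_L$ are bounded independently of $L$.

**Step 5: the limit.** Along a sequence $L\to\infty$, the radii $\rho_L$ converge to some $\rho_\infty$, and $u_L$ converges in $C^1_{\rm loc}(\mathbb R^N)$ to an entire solution $u$ with $U\le u\le b$. Thus $u=b$ for $|y|\ge H-1$. Its function $\psi$ satisfies $\psi(\rho_\infty)=\psi_0>0$, while $\psi(r)\to0$ as $r\to\infty$ by (19). So $u$ depends on $x'$. ∎

**Proof of Theorem 3.** Let $u_0$ solve (P). If it is not one-dimensional, there is nothing to prove, so assume that $u_0=u_0(y)$. Replacing $u_0(y)$ by $-u_0(-y)$ and $f(s)$ by $-f(-s)$ if necessary, we may assume that $W|_{[a,b]}$ is monotone near $a$. It is then nondecreasing there. By Lemma 8, Proposition 12 applies. Let $u$ and $H$ be as given there.

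For $u_0$, the quantity $T_{NN}=W(u_0)-|u_0'|^p/p'$ is constant by Lemma 7, and it tends to zero at infinity. So $|u_0'|=h(u_0)$. On a component of $\{a<u_0<b\}$, the function $Z(u_0)$ is thus affine with slope $\pm1$. As $\ell<\infty$, this component is bounded, and $u_0=b$ at one of its endpoints. After a translation, $u_0(0)=b$ and $u_0'(0)=0$. Define
$$
\hat u(x',y)=\begin{cases}u_0(y+H),&y\le-H,\\ u(x',y),&|y|\le H,\\ u_0(y-H),&y\ge H.\end{cases}
$$
The values and gradients match on $y=\pm H$. So $\hat u$ is a $C^1$ weak solution of (P), and it is not one-dimensional. ∎

## 6. Proofs of the corollaries

**Proof of Corollary 2.** Let $u$ solve (P). Since $u$ is not constant, (3) shows that a layer exists. If $c$ is an endpoint of any layer $(a,b)$, then $W(c)=f(c)=0$ by Lemma 8, so $W(s)=O(|s-c|^p)$. Hence $\alpha=-\infty$ and $\beta=+\infty$.

By (11), the truncation $v=g(y+M)$ takes all its values in $(a,b)$. Therefore $u=v$, $(a,b)=(-1,1)$ and $u_y=h(u)>0$. The profile $g$ is determined by $f$ and $p$ up to translation, which gives uniqueness. ∎

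**Proof of Corollary 4.** If $f$ has finitely many zeros, then $W$ is monotone in a one-sided neighbourhood of each endpoint of each layer. Part 1 thus follows from Theorems 1 and 3.

Now assume $(h_f)$. If $p\le2$ or $N\le3$, use Corollary 2 or Theorem 1(b). Let $p>2$ and $N\ge4$. Near $\pm1$, the potential $W(s)$ is comparable to $(s\mp1)^2$, so $W^{-1/p}$ is integrable there. In particular there is a layer $(-1,b)$, and for this layer $\alpha>-\infty$.

If $b=1$, then $\beta<\infty$ for the same reason. If $b<1$, a solution of (P) takes the value $b$, and $\beta<\infty$ because the function $z$ of Section 3 is finite. So the layer has finite width, and Theorem 3 applies. ∎
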